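\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The non-orientable ribbon genera of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Batson conjectured that the non-orientable $4$--genus of a torus knot is its pinch number. Lobb and others found counterexamples, given by ribbon surfaces which beat the pinch number by one. We prove that, for ribbon surfaces, the conjecture holds for every torus knot of odd braid index and fails by at most one for every torus knot of even braid index. For an arbitrary smooth surface, the same bounds hold after the number of local maxima is added to the first Betti number. The proof uses an abelian gauge theory on a positive definite $4$--orbifold.
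\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The {\it non-orientable $4$--genus\/} $\gamma_4(K)$ of a knot $K\subset S^3$ is the least first Betti number of a non-orientable surface $F\subset B^4$ bounded by $K$. All our surfaces are smooth, compact, connected and properly embedded. We assume that $F$ misses the origin and that the radius is a Morse function on $F$, and we write $m(F)$ for the number of its interior local maxima. If $m(F)=0$, then $F$ is a {\it ribbon surface\/}. Allowing only ribbon surfaces in the definition of $\gamma_4(K)$ gives the {\it non-orientable ribbon genus\/} $\gamma_r(K)$, which was studied by Gilmer and Livingston \cite{GL11}.

A {\it pinch move\/} on the torus knot $T_{p,q}$ is the surgery along a band which lies on the standard torus and joins two adjacent strands. The {\it pinch number\/} $P(p,q)$ counts the pinch moves needed to reach the unknot. These moves trace out a non-orientable ribbon surface, so a non-trivial torus knot satisfies
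\[
\gamma_4(T_{p,q})\le\gamma_r(T_{p,q})\le P(p,q).
\]
As an analogue of the Milnor conjecture, Batson \cite{Bat14} conjectured that $\gamma_4(T_{p,q})=P(p,q)$. Lobb \cite{Lob19} disproved this by finding a M\"obius band bounded by $T_{4,9}$, whose pinch number is two. Further counterexamples appear in \cite{JV21,Lon20,Sin25}. In all of these, the smaller parameter is even, the surface is ribbon, and its first Betti number is $P(p,q)-1$. This led to two questions. Can the gap be arbitrarily large (\cite[Section 6]{JV21}, \cite[Question 4.2]{Lon20})? Is there a counterexample with both parameters odd (\cite[Question 2]{BKST25})?

In this paper, we answer both questions negatively for ribbon surfaces.

\begin{theorem}\label{thm_main}
Let $1<p<q$ be relatively prime integers, and let $F\subset B^4$ be a surface bounded by $T_{p,q}$, orientable or not. Then
\[
b_1(F)+m(F)\ge
\begin{cases}
P(p,q)&\text{if $p$ is odd},\\
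P(p,q)-1&\text{if $p$ is even}.
\end{cases}
\]
In particular, $\gamma_r(T_{p,q})=P(p,q)$ if $p$ is odd, and $\gamma_r(T_{p,q})$ is $P(p,q)-1$ or $P(p,q)$ if $p$ is even.
\end{theorem}

Both values occur for even $p$. For $n\ge2$, the knot $T_{2n,4n+1}$ has pinch number $n$ and reaches $T_{4,9}$ after $n-2$ pinch moves \cite{JV21}. Hence its non-orientable ribbon genus is $n-1$. On the other hand, $\gamma_4(T_{4,5})=P(4,5)=2$ by \cite{BKST25}.

Himeno \cite{Him25} proved that $P(p,q)$ band surgeries are necessary to unknot $T_{p,q}$. His argument rests on the torsion order of Gong and Marengon \cite{GM23}. This invariant is unbounded on ribbon knots, so it does not bound $\gamma_r$. Theorem \ref{thm_main} shows that the unknot can be replaced by an arbitrary ribbon knot, with no loss for odd $p$ and a loss of at most one band for even $p$.

Lower bounds for $\gamma_4$ from Heegaard Floer theory \cite{Bat14,OSS17,BKST25} are sharp on several infinite families of torus knots; see also \cite{JV21}, and \cite{Jo26} for recent obstructions to M\"obius bands. However, as observed in \cite{BKST25}, the Heegaard Floer bounds are at most one on $T_{p,2kp+1}$, whose pinch number is $\lfloor p/2\rfloor$.

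We deduce Theorem \ref{thm_main} from a statement on the normal Euler number $e(F)$. It is taken relative to the Seifert framing, so that the standard M\"obius band of the positive trefoil has $e=-6$. If $p$ is even, put $\varepsilon=1$ and $c=0$. If $p$ is odd, put $\varepsilon=0$, and let $c$ be the unique integer with $c\equiv q\pmod2$ and $|q/p-c|<1$. In both cases, set $e_0=c-pq$.

\begin{theorem}\label{thm_euler}
Let $p,q$ and $F$ be as in Theorem \ref{thm_main}, and write $P=P(p,q)$. Then
\begin{equation}\label{eq_euler}
-2\bigl(b_1(F)-P\bigr)\le e(F)-e_0\le 2\bigl(b_1(F)-P\bigr)+4m(F)+4\varepsilon.
\end{equation}
If $p$ is odd, then a pair $(e,b)$ equals $(e(F),b_1(F))$ for a non-orientable ribbon surface $F$ bounded by $T_{p,q}$ if and only if
\[
|e-e_0|\le2(b-P)\quad\text{and}\quad e-e_0\equiv2(b-P)\pmod4.
\]
\end{theorem}

The last statement solves the ribbon version of Allen's geography problem \cite{All23} for these knots. The left inequality of \eqref{eq_euler} is known. It follows from \cite{OSS17,JV21}, and Sabloff \cite{Sab23} used it to show that Batson's surface is minimal for its normal Euler number. Cooper \cite{Coo26} has extended it to links of plane curve singularities. Our contribution is the right inequality.

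The key ingredient is an index inequality, Theorem \ref{thm_index}. We embed $B^4$ in the weighted projective plane $\PP(1,p,q)$, cap $F$ off by a disk, and make the resulting surface an orbifold locus of order two. For ribbon $F$, we show that the operator $d^*\oplus d^+$, twisted by any orbifold line bundle, has non-positive index. For a flat bundle, this is one half of the Gordon--Litherland inequality \cite{GL78}. The new information comes from bundles which are not flat.

To prove the index inequality, we use a system of equations for a $U(1)$ connection and a twisted $1$--form. It is an $SU(1,1)$ form of the Kapustin--Witten equations \cite{KW07}, and also a Seiberg--Witten system with two spinors. The solutions of such a system can be unbounded \cite{Tau16}. We exclude this by deforming the equations with a Morse function, following Witten \cite{Wit82}. If $F$ is ribbon, then a divergent sequence of solutions concentrates on a sphere with three cone points. There it produces a non-zero holomorphic quadratic differential, which is impossible. The inequality then follows as in the proof of Donaldson's theorem by Bauer and Furuta \cite{BF04}. Closing up a Seifert fibered boundary by an orbifold disk bundle goes back to Fintushel and Stern \cite{FS85}.

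\begin{remark}
We do not know whether the term $m(F)$ can be removed, so the two questions above remain open for $\gamma_4$ itself; see Remark \ref{rem_maxima}. By Theorem \ref{thm_main}, a positive answer to either one would give a torus knot with $\gamma_4<\gamma_r$.
\end{remark}

\section{The pinch number and lattice points}

In this section, we relate the pinch number to a count of lattice points. From now on, $1<p<q$ are relatively prime, $K$ is the positive torus knot $T_{p,q}$, $P=P(p,q)$ and $g=(p-1)(q-1)/2$.

Let $\upsilon(K)$ be the upsilon invariant of Ozsv\'ath, Stipsicz and Szab\'o.

\begin{proposition}[Theorem 1.1 of \cite{OSS17}]\label{prop_OSS}
Every surface $F\subset B^4$ bounded by $K$ satisfies $|4\upsilon(K)-e(F)|\le2b_1(F)$.
\end{proposition}

Jabuka and Van Cott computed $\upsilon(K)$. In our notation, their formula reads as follows.

\begin{lemma}\label{lem_JV}
$4\upsilon(K)=2P+e_0$.
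\end{lemma}
\begin{proof}
Let $(u,v)=(p,q)$ if $p$ is odd, and $(u,v)=(q,p)$ if $p$ is even. By \cite[Theorem 1.13]{JV21}, the pinch moves on $T_{u,v}$ end at an unknot $T_{1,v_0}$, and $4\upsilon(K)=2P+v_0-pq$. We check that $v_0=c$.

A pinch move preserves the parity of each parameter, so $v_0\equiv v\pmod2$. By \cite[Theorem 2.7]{JV21} (see the proof of \cite[Proposition 2.3]{Him25}),
\[
\frac vu=v_0+\cfrac{\pm2}{a_1+\cfrac{\pm1}{\cdots+\cfrac{\pm1}{a_P}}}
\]
with $a_1\ge3$ and $a_2,\ldots,a_P\ge2$. By downward induction, the denominator starting with $a_i$ exceeds $1$ for $i\ge2$, and so the one starting with $a_1$ exceeds $2$. Hence $|v/u-v_0|<1$. Together with the parity, this gives $v_0=c$ in both cases.
\end{proof}

For an integer $x\ge0$, put
\[
N(x)=\#\{(i,j)\in\Z^2\mid i,j\ge1,\ ip+jq\le x\},\qquad W(x)=2N(x)-x.
\]

\begin{lemma}\label{lem_count}
The following hold.
\begin{enumerate}
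\item $W(x+p)-W(x)=2\lfloor x/q\rfloor-p$ for $x\ge0$.
\item $N(x)+N(pq-1-x)=W(x)+g+\lfloor x/p\rfloor+\lfloor x/q\rfloor$ for $0\le x<pq$.
\item There is an integer $x_0$ with $0<x_0\le(pq+p+q-1)/2$ such that
\[
W(x_0)=-\upsilon(K)-g-p-q+1.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Among the pairs counted by $N(x+p)$, there are $N(x)$ with $i\ge2$ and $\lfloor x/q\rfloor$ with $i=1$.

(2) Call an integer {\it representable\/} if it equals $ip+jq$ with $i,j\ge1$. Below $pq$, such a representation is unique. Let $0<s<pq$. If $p$ or $q$ divides $s$, then neither $s$ nor $pq-s$ is representable. Otherwise, write $s=ip+jq$ with $0<j<p$ and $i\ne0$. Then $pq-s=-ip+(p-j)q$, and exactly one of $s$ and $pq-s$ is representable. Thus $N(pq-1)=g$, and counting over $1\le s\le x$ gives
\[
N(x)+\bigl(g-N(pq-1-x)\bigr)=x-\lfloor x/p\rfloor-\lfloor x/q\rfloor.
\]

(3) Let $\Gamma=\{ip+jq\mid i,j\ge0\}$ and $w(n)=2\#(\Gamma\cap[0,n))+g-n$. The semigroup formula for the upsilon invariant \cite{BL16} states that
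\[
-\upsilon(K)=\min_{0\le n\le2g}w(n).
\]
Exactly one of $s$ and $2g-1-s$ belongs to $\Gamma$, so $w(n)=w(2g-n)$. Hence the minimum is attained at some $n\le g$. Since $\#(\Gamma\cap[0,n))=N(n+p+q-1)$, we can take $x_0=n+p+q-1$.
\end{proof}

\begin{proposition}\label{prop_lattice}
There is an integer $k$ with $0<k<pq$ such that
\[
4g-4\bigl(N(k)+N(pq-1-k)\bigr)\ge2P-e_0-4\varepsilon.
\]
\end{proposition}
\begin{proof}
Take $x_0$ as in Lemma \ref{lem_count}(3), and note that $x_0<pq$. We first find $k$ with $0<k\le x_0$ and
\begin{equation}\label{eq_k}
W(k)+\lfloor k/p\rfloor+\lfloor k/q\rfloor\le W(x_0)+\frac{p+q+c-1}2+\varepsilon.
\end{equation}

\begin{itemize}
\item[{\bf Case 1:}] $p$ is even.
Starting from $x_0$, subtract $p$ as long as the current value is at least $pq/2+p$, and let $k$ be the result. By Lemma \ref{lem_count}(1), no step increases $W$. Since $k<pq/2+p$ and $q$ is odd, we have $\lfloor k/p\rfloor\le(q+1)/2$ and $\lfloor k/q\rfloor\le p/2$. This gives \eqref{eq_k}.

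\item[{\bf Case 2:}] $p$ is odd.
From $q/p<c+1$, we get $x_0/p<(q+c)/2+1$. As $q+c$ is even, $\lfloor x_0/p\rfloor\le(q+c)/2$. If $\lfloor x_0/q\rfloor\le(p-1)/2$, then $k=x_0$ satisfies \eqref{eq_k}. Otherwise,
\[
\frac{(p+1)q}2\le x_0<\frac{(p+1)q}2+p,
\]
and we put $k=x_0-p$. Then $\lfloor k/q\rfloor=(p-1)/2$ and $\lfloor k/p\rfloor\le(q+c)/2-1$. Lemma \ref{lem_count}(1) gives $W(k)=W(x_0)+1$, so \eqref{eq_k} holds again.
\end{itemize}

By \eqref{eq_k} and Lemma \ref{lem_count}(2),(3),
\[
N(k)+N(pq-1-k)\le-\upsilon(K)-\frac{p+q-1}2+\frac c2+\varepsilon.
\]
Since $4g=2pq-2(p+q-1)$, the left side of the desired inequality is at least $4\upsilon(K)-2e_0-4\varepsilon$. Lemma \ref{lem_JV} completes the proof.
\end{proof}

\section{An orbifold associated with a surface}

In this section, we construct a closed orbifold from a surface bounded by $K$, and compute the indices of some elliptic operators on it. Bundles, metrics and sections on an orbifold are equivariant objects in its charts. We use Hodge theory and Dolbeault's theorem for orbifolds \cite{Bai56}.

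Let $X$ be a closed oriented Riemannian $4$--orbifold, and let $L$ be a Hermitian line bundle on $X$ with a unitary connection $A$. We write $\ind(X,L)$ for the complex index of
\[
d_A^*\oplus d_A^+\colon\Omega^1(L)\longrightarrow\Omega^0(L)\oplus\Omega^+(L).
\]
It does not depend on the metric or on $A$.

\subsection{The construction}

Let $\PP=\PP(1,p,q)$ have coordinates $[z:x:y]$ of weights $1,p,q$. We identify $B^4$ with the unit ball in the chart $\{z=1\}=\C^2$. The closure of its complement is
\[
V_0=\{(z,x,y)\mid |z|\le1,\ |x|^2+|y|^2=1\}/S^1.
\]
This is the unit disk bundle of an orbifold line bundle over $\{z=0\}$, which is a sphere with cone points of orders $p$ and $q$. The curve $x^q+y^p=0$ meets $V_0$ in one regular fiber $D$, and $\partial D=K$.

Give $D$ the isotropy group $\Z/2$, and call the resulting orbifold $V$. It is the unit disk bundle of an orbifold line bundle over the sphere with three cone points of orders $2$, $p$ and $q$.

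For a surface $F\subset B^4$ bounded by $K$, let $\Sigma_F$ be the double cover of $B^4$ branched along $F$, with covering involution $\tau$. By \cite[Lemma 1]{GL11} and \cite{GL78}, we have $b_1(\Sigma_F)=0$ and $b_2(\Sigma_F)=b_1(F)$, and the signature of $\Sigma_F$ is $\sigma(K)-e(F)/2$. Since $\partial\Sigma_F$ is a rational homology sphere,
\begin{equation}\label{eq_bplus}
b^+(\Sigma_F)=\tfrac12b_1(F)+\tfrac12\sigma(K)-\tfrac14e(F).
\end{equation}
Let $B_F$ be the orbifold $\Sigma_F/\tau$, and put
\[
X_F=V\cup B_F.
\]
Its underlying oriented space is $\PP$.

\begin{definition}\label{def_adm}
A closed connected oriented $4$--orbifold $X$ is {\it admissible\/} if $b_1(X)=b^-(X)=0$ and there is a smooth function $f\colon X\to[0,\infty)$ such that
\begin{itemize}
\item $V=\{f\le1/2\}$ is the unit disk bundle of a Hermitian orbifold line bundle over a sphere $S$ with three cone points,
\item $f=r^2/2$ on $V$, where $r$ is the norm on the fibers, and
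\item in the orbifold charts, every critical point of $f$ outside $V$ is non-degenerate and has index at least $2$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem_adm}
If $F$ is a ribbon surface, then $X_F$ is admissible.
\end{lemma}
\begin{proof}
The space $\PP$ has the rational cohomology of $\C P^2$ and is positive definite, so $b_1(X_F)=b^-(X_F)=0$.

Let $\rho$ be the square of the radius on $B^4$, and let $\tilde\rho$ be its pullback to $\Sigma_F$. Off the branch locus, the critical points of $\tilde\rho$ are the two preimages of the origin, and they have index $0$. Near the branch locus, the covering map is $(u,w)\mapsto(u,w^2)$, where $u$ is a coordinate on $F$ and $w\in\C$. Thus
\[
\tilde\rho(u,w)=\rho|_F(u)+\re\bigl(\lambda(u)w^2\bigr)+O(|w|^4)
\]
for a complex valued function $\lambda$. The point $(u,0)$ is critical exactly when $u$ is critical for $\rho|_F$. In that case $\lambda(u)\ne0$, because $d\rho$ does not vanish on $F$. So the critical point is non-degenerate, and its index is one more than that of $u$.

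As $F$ is ribbon, all critical points of $\tilde\rho$ have index at most $2$. Put $f=3/2-\tilde\rho$ on $B_F$ and $f=r^2/2$ on $V$. This function is smooth if we glue by collars whose normal coordinate is $f$, and it has the required properties.
\end{proof}

\subsection{Line bundles and their indices}

\begin{proposition}\label{prop_index}
Let $F\subset B^4$ be a surface bounded by $K$. For each integer $k$ with $0<k<pq$, there is a line bundle $L_k$ on $X_F$ such that
\[
-\ind(X_F,L_k)=N(k-1)+N(pq-1-k)-g+\tfrac12b_1(F)-\tfrac14e(F).
\]
\end{proposition}
\begin{proof}
First, we treat the Milnor fiber. For small $\delta>0$, consider the smooth curve
\[
C=\{x^q+y^p=\delta z^{pq}\}\subset\PP.
\]
It misses the singular points of $\PP$, and $C\cap V_0$ is isotopic to $D$. After this isotopy, $F_0=C\cap B^4$ is an orientable surface of genus $g$ bounded by $K$. Hence $X_{F_0}$ is the complex orbifold obtained from $\PP$ by adjoining, in each chart, a square root $w$ of an equation of $C$.

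Let $R$ be the line bundle of the divisor $\{w=0\}$, and put $L_k=R\otimes\OO(-k)$. An even function of $w$ with at most a simple pole along $w=0$ is holomorphic, and an even function vanishing there is divisible by $w^2$. So the sheaves of invariant holomorphic sections of $L_k$ and $L_k^{-1}$ are $\OO_\PP(-k)$ and $\OO_\PP(k-pq)$, respectively.

For $j>0$, the cohomology of $\OO_\PP(-j)$ lies in degree $2$. Its dimension is the number of monomials of weighted degree $j-1-p-q$ \cite{Dol82}, which is $N(j-1)$. On a Hermitian surface, the symbol of $d^*\oplus d^+$ is the direct sum of the symbol of $\bar\partial^*\oplus\bar\partial$ on $(0,1)$--forms and its complex conjugate. Therefore
\[
-\ind(X_{F_0},L_k)=\chi(L_k)+\chi(L_k^{-1})=N(k-1)+N(pq-1-k).
\]
This is the assertion for $F_0$, since $b_1(F_0)=2g$ and $e(F_0)=0$.

Next, we treat a general $F$. Let $I_F$ be the flat line bundle on $B_F$ whose sections are the $\tau$--anti-invariant functions on $\Sigma_F$. Over $B_{F_0}$, the bundle $\OO(-k)$ is trivial and $R$ has the anti-invariant frame $1/w$, where $w^2=x^q+y^p-\delta$. Hence $L_k$ restricts to $I_{F_0}$. As $I_F$ and $I_{F_0}$ agree on the boundary, we can define $L_k$ on $X_F$ by gluing $L_k|_V$ to $I_F$.

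Kawasaki's theorem \cite{Kaw81} expresses the index as an integral of local terms. So the difference
\[
\ind(X_F,L_k)-\ind(X_{F_0},L_k)
\]
does not change when the common piece $(V,L_k)$ is replaced by $(-B_{F_0},I_{F_0})$. After this replacement, the first operator is $d^*\oplus d^+$ on the anti-invariant forms of the closed manifold $-\Sigma_{F_0}\cup\Sigma_F$. This manifold has $b_1=0$. Its quotient is $S^4$, so all of its second cohomology is anti-invariant. The index is thus $-b^+(-\Sigma_{F_0})-b^+(\Sigma_F)$, and likewise for $F_0$ in place of $F$. By \eqref{eq_bplus}, the difference equals
\[
b^+(\Sigma_{F_0})-b^+(\Sigma_F)=g-\tfrac12b_1(F)+\tfrac14e(F).\qedhere
\]
\end{proof}

\section{A gauge theory on an admissible orbifold}

In this section, we introduce the equations and bound their solutions. We fix an admissible orbifold $X$, with $f$, $V$ and $S$ as in Definition \ref{def_adm}, and a Hermitian line bundle $L$ on $X$.

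We choose a metric $h$ on $X$ as follows. Take a metric $h_S$ on $S$ and a unitary connection on the disk bundle $\pi\colon V\to S$. In a local unitary fiber coordinate $\zeta$, with connection form $i\vartheta$, put
\begin{equation}\label{eq_metric}
h=\pi^*h_S+|d\zeta+i\vartheta\zeta|^2\quad\text{on }V.
\end{equation}
A $1$--form on $V$ splits as $a=a^H+a^V$ into horizontal and vertical parts. On $V$, we have $\nabla f=r\partial_r$. Hence the Hessian $\nabla^2f=\frac12\mathcal L_{\nabla f}h$ is the second summand of \eqref{eq_metric}, that is,
\begin{equation}\label{eq_hess}
\nabla^2f(a,\bar a)=|a^V|^2\quad\text{on }V.
\end{equation}
Near a critical point outside $V$, the equivariant Morse lemma gives coordinates $(x,y)\in\R^j\times\R^{4-j}$, with $j\ge2$, in which the isotropy group acts orthogonally and
\begin{equation}\label{eq_morse}
f=\text{const}+\tfrac12\bigl(|y|^2-|x|^2\bigr).
\end{equation}
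There we let $h$ be the Euclidean metric. Elsewhere $h$ is arbitrary.

\subsection{The equations}

For a unitary connection $A$ on $L$, let $\omega_A$ be $i$ times its curvature. This real $2$--form represents $2\pi c_1(L)$. For $a\in\Omega^1(L)$, put
\[
\mu(a)=i\,a\wedge\bar a.
\]
This is a real $2$--form with $\mu(a)\wedge\mu(a)=0$.

For a parameter $t\ge1$, we use the measure
\[
d\nu=\frac t{2\pi}e^{-tf}\,d\mathrm{vol}.
\]
We write $\|\cdot\|_t$ for the norm of $L^2(d\nu)$, and $\|\cdot\|$ for the usual $L^2$ norm. For a vector field $Y$ and a function $u$,
\begin{equation}\label{eq_parts}
\int_XY(u)\,d\nu=\int_Xu\,(t\,Yf-\dv Y)\,d\nu.
\end{equation}
The adjoint of $d_A\colon\Omega^0(L)\to\Omega^1(L)$ with respect to $d\nu$ is $\delta_Aa=d_A^*a+t\,a(\nabla f)$.

We study the equations
\begin{equation}\label{eq_main}
\bigl(\omega_A+\mu(a)\bigr)^-=0,\qquad d_A^+a=0,\qquad\delta_Aa=0
\end{equation}
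for a pair $(A,a)$. Note that the first equation takes the anti-self-dual part, while the second takes the self-dual part. This choice gives the following version of the Chern--Weil identity of \cite{KW07}.

\begin{lemma}\label{lem_energy}
Let $(A,a)$ be a solution of \eqref{eq_main}, and put $G=\omega_A+\mu(a)$. Then
\[
\|G\|^2+2\|d_Aa\|^2=4\pi^2c_1(L)^2[X].
\]
\end{lemma}
\begin{proof}
For any pair $(A,a)$, Stokes' theorem applied to $d_Aa\wedge\bar a$ gives
\begin{equation}\label{eq_stokes}
\|d_A^+a\|^2-\|d_A^-a\|^2=\int_X\omega_A\wedge\mu(a).
\end{equation}
For a solution, $G$ is self-dual and $d_Aa$ is anti-self-dual. Hence
\[
\|G\|^2=\int_X\omega_A\wedge\omega_A+2\int_X\omega_A\wedge\mu(a)=4\pi^2c_1(L)^2[X]-2\|d_Aa\|^2.\qedhere
\]
\end{proof}

\subsection{Weighted estimates}

In this and the next subsection, $C$ denotes constants which do not depend on $t$, $A$ or $a$. Put
\[
Q_t(A,a)=\int_X\bigl(|\nabla_Aa|^2+t\,\nabla^2f(a,\bar a)\bigr)\,d\nu.
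\]

\begin{lemma}\label{lem_upper}
Every solution of \eqref{eq_main} satisfies
\[
Q_t(A,a)+\tfrac12\|\mu(a)\|_t^2\le C\bigl(t+\|a\|_t^2\bigr).
\]
\end{lemma}
\begin{proof}
Any pair $(A,a)$ satisfies the weighted Bochner formula
\begin{equation}\label{eq_bochner}
\|d_Aa\|_t^2+\|\delta_Aa\|_t^2=Q_t(A,a)+\int_X\bigl(\Ric(a,\bar a)-\langle\omega_A,\mu(a)\rangle\bigr)\,d\nu.
\end{equation}
We recall the derivation in order to fix the signs. With summation over repeated indices, $|d_Aa|^2=|\nabla_Aa|^2-\nabla_ja_k\overline{\nabla_ka_j}$. Integrating by parts, the second term contributes the integral of $\bar a_j(\nabla_k-t\nabla_kf)\nabla_ja_k$. Now
\[
(\nabla_k-t\nabla_kf)\nabla_ja_k=-\nabla_j\delta_Aa+\bigl(t\nabla_j\nabla_kf+\Ric_{jk}-i(\omega_A)_{kj}\bigr)a_k,
\]
and $i(\omega_A)_{kj}a_k\bar a_j=\langle\omega_A,\mu(a)\rangle$. This proves \eqref{eq_bochner}.

For a solution, we have $\delta_Aa=0$ and
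\[
-\langle\omega_A,\mu(a)\rangle=|\mu(a)|^2-\langle G,\mu(a)\rangle\ge\tfrac12|\mu(a)|^2-\tfrac12|G|^2.
\]
Since $f\ge0$, Lemma \ref{lem_energy} gives
\begin{equation}\label{eq_wenergy}
\|G\|_t^2+\|d_Aa\|_t^2\le Ct.
\end{equation}
The lemma follows from these estimates and \eqref{eq_bochner}.
\end{proof}

The next lemma is the only place where the condition on the indices is used.

\begin{lemma}\label{lem_lower}
If $t$ is sufficiently large, then every pair $(A,a)$ satisfies
\begin{multline*}
\|\nabla_Aa\|_t^2+t\int_{X\setminus V}|a|^2\,d\nu+t\int_V\bigl(r^2|a|^2+|a^V|^2\bigr)\,d\nu\\
\le10\,Q_t(A,a)+81\|a\|_t^2.
\end{multline*}
\end{lemma}
\begin{proof}
Let $Y$ be a vector field, with dual $1$--form $Y^\flat$. Then
\[
0\le|\nabla_Aa-tY^\flat\otimes a|^2=|\nabla_Aa|^2-tY(|a|^2)+t^2|Y|^2|a|^2.
\]
Integrating and using \eqref{eq_parts}, we obtain
\begin{equation}\label{eq_hardy}
\|\nabla_Aa\|_t^2\ge\int_XU_t|a|^2\,d\nu,\qquad U_t=t^2\bigl(Yf-|Y|^2\bigr)-t\dv Y.
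\end{equation}

We take $Y=\frac12r^3\partial_r$ on $V$. On a small ball around each critical point outside $V$, we take
\[
Y=-\tfrac34\,x\cdot\partial_x+\tfrac18\,y\cdot\partial_y
\]
in the coordinates of \eqref{eq_morse}. These fields satisfy $Yf>|Y|^2$ wherever $df\ne0$, and so does $\frac12\nabla f$. This condition is convex in $Y$. So a partition of unity extends $Y$ to $X$ in such a way that $Yf>|Y|^2$ at every regular point of $f$.

We estimate $E=9U_t|a|^2+10t\,\nabla^2f(a,\bar a)$ in three regions.
\begin{itemize}
\item On $V$, we have $Yf-|Y|^2\ge r^4/4$ and $\dv Y=2r^2$. Thus
\[
U_t\ge\tfrac14t^2r^4-2tr^2\ge tr^2-9.
\]
By \eqref{eq_hess}, $E\ge t(r^2|a|^2+|a^V|^2)-81|a|^2$.
\item On the ball around a critical point of index $j\ge2$, we have
\[
-\dv Y=\tfrac34j-\tfrac18(4-j)\ge\tfrac54
\]
and $\nabla^2f\ge-h$. Thus $E\ge(\frac{45}4-10)t|a|^2\ge t|a|^2$.
\item On the rest of $X$, the function $Yf-|Y|^2$ has a positive lower bound. Thus $E\ge t|a|^2$ for large $t$.
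\end{itemize}
By \eqref{eq_hardy}, $10\,Q_t(A,a)\ge\|\nabla_Aa\|_t^2+\int_XE\,d\nu$, and the lemma follows.
\end{proof}

\subsection{The a priori bound}

By the last two lemmas, large solutions concentrate near $S$. We now rule them out, using an analogue of the Hopf differential of a harmonic map.

\begin{proposition}\label{prop_bound}
For every sufficiently large $t$, the norm $\|a\|$ is bounded on the set of solutions of \eqref{eq_main}.
\end{proposition}
\begin{proof}
Suppose not. Then there are parameters $t_n\to\infty$ and corresponding solutions $(A_n,a_n)$ with $\|a_n\|_{t_n}\ge t_n$. Put $b_n=a_n/\|a_n\|_{t_n}$. We omit the subscript $n$ below, and all limits are taken as $n\to\infty$.

Dividing the inequality of Lemma \ref{lem_upper} by $\|a\|_t^2$, we get
\[
Q_t(A,b)+\tfrac12\|a\|_t^2\,\|\mu(b)\|_t^2\le C.
\]
Together with Lemma \ref{lem_lower} and \eqref{eq_wenergy}, this yields
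\begin{gather}
\|b\|_t=1,\qquad\|\nabla_Ab\|_t\le C,\qquad\|\mu(b)\|_t\to0,\qquad\|d_Ab\|_t\to0,\label{eq_lim1}\\
\int_{X\setminus V}|b|^2\,d\nu+\int_V\bigl(r^2|b|^2+|b^V|^2\bigr)\,d\nu\to0.\label{eq_lim2}
\end{gather}

Consider the symmetric tensor $T=\re(b\otimes\bar b)$. On $V$, let $\Phi$ be the trace-free part of the restriction of $T$ to the horizontal planes. We regard $\Phi$ as a section of $\pi^*\mathrm{Sym}^2_0T^*S$. Let $\beta_1,\beta_2$ be the components of $b^H$ in an orthonormal frame. Then
\[
2|\Phi|^2=\bigl(|\beta_1|^2-|\beta_2|^2\bigr)^2+4(\re\beta_1\bar\beta_2)^2=|b^H|^4-4(\operatorname{Im}\beta_1\bar\beta_2)^2.
\]
Since $2|\operatorname{Im}\beta_1\bar\beta_2|\le|\mu(b)|$, we have
\begin{equation}\label{eq_hopf}
|b^H|^2\le\sqrt2\,|\Phi|+|\mu(b)|.
\end{equation}
Fix a cutoff function $\kappa(r)$ with values in $[0,1]$, equal to $1$ for $r\le1/2$ and to $0$ near $r=1$. Note that $\nu(V)$ is at most the area of $S$, and that $|\nabla(\kappa\Phi)|\le C(|b|\,|\nabla_Ab|+|b|^2)$. Hence \eqref{eq_lim1}, \eqref{eq_lim2} and \eqref{eq_hopf} imply
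\begin{equation}\label{eq_Phi}
\liminf\int_V|\kappa\Phi|\,d\nu\ge\frac1{\sqrt2},\qquad\int_V\bigl(|\kappa\Phi|+|\nabla(\kappa\Phi)|\bigr)\,d\nu\le C.
\end{equation}

First, we extract a non-zero limit on $S$. Extend $\kappa\Phi$ by zero to the whole fibers $\C$. The measure $d\nu$ is locally the product of the area of $S$ and the Gaussian probability measure $d\gamma=\frac t{2\pi}e^{-t|\zeta|^2/2}d^2\zeta$. Define a section of $\mathrm{Sym}^2_0T^*S$ by the fiber integral
\[
\Psi=\int_\C\kappa\Phi\,d\gamma.
\]
Let $\tilde v$ denote the horizontal lift of a vector field $v$ on $S$. As $d\gamma$ is rotation invariant, $\nabla_v\Psi=\int_\C\nabla_{\tilde v}(\kappa\Phi)\,d\gamma$. By \eqref{eq_Phi}, $\Psi$ and $\nabla\Psi$ are bounded in $L^1(S)$. After passing to a subsequence, $\Psi$ converges in $L^1(S)$ to a section $\Psi_\infty$.

The Gaussian Poincar\'e inequality in $L^1$ states that
\[
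\int_\C\Bigl|u-\int_\C u\,d\gamma\Bigr|\,d\gamma\le Ct^{-1/2}\int_\C|\nabla u|\,d\gamma.
\]
Applying it on each fiber, we get $\int_V|\kappa\Phi-\pi^*\Psi|\,d\nu\to0$. Hence $\|\Psi_\infty\|_{L^1}\ge1/\sqrt2$ by \eqref{eq_Phi}.

Second, we show that $\Psi_\infty$ is divergence-free. Fix a vector field $v$ on $S$, and put $Z=\kappa\tilde v$. Pointwise,
\[
\re\langle d_A(b(Z)),b\rangle=\tfrac12Z(|b|^2)-\re\langle\iota_Zd_Ab,b\rangle+\tfrac12\langle T,\mathcal L_Zh\rangle.
\]
The integral of the left side against $d\nu$ vanishes, because $\delta_Ab=0$. We have $Zf=0$ and $\dv Z=\frac12\langle h,\mathcal L_Zh\rangle$. So \eqref{eq_parts} and \eqref{eq_lim1} give
\begin{equation}\label{eq_stress}
\int_V\bigl\langle T-\tfrac12|b|^2h,\mathcal L_Zh\bigr\rangle\,d\nu=2\re\int_V\langle\iota_Zd_Ab,b\rangle\,d\nu\to0.
\end{equation}
For the form $\eta=d\zeta+i\vartheta\zeta$ of \eqref{eq_metric}, Cartan's formula gives $\mathcal L_{\tilde v}\eta=i\zeta\,\iota_vd\vartheta-i\vartheta(v)\eta$. Thus $\mathcal L_{\tilde v}|\eta|^2=O(r)$. Since $d\kappa$ vanishes near $r=0$, it follows that
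\[
\mathcal L_Zh=\kappa\,\pi^*\mathcal L_vh_S+O(r).
\]
The horizontal part of $T-\frac12|b|^2h$ is $\Phi-\frac12|b^V|^2\pi^*h_S$. So the integrand on the left of \eqref{eq_stress} is
\[
\langle\kappa\Phi,\pi^*\mathcal L_vh_S\rangle+O\bigl(r|b|^2+|b^V|^2\bigr).
\]
The integral of the error term tends to zero by \eqref{eq_lim2}. Therefore
\begin{equation}\label{eq_weak}
\int_S\langle\Psi_\infty,\mathcal L_vh_S\rangle=0\quad\text{for every }v.
\end{equation}

Finally, write $\Psi_\infty=\re(\psi\,d\xi^2)$ in a conformal coordinate $\xi$ of an orbifold chart of $S$. By averaging over the isotropy group, \eqref{eq_weak} holds for all compactly supported vector fields in the chart. It says that $\bar\partial\psi=0$ weakly, so $\psi$ is holomorphic. At a cone point of order $s$, invariance gives $\psi(\xi)=\xi^{s-2}\phi(\xi^s)$ with $\phi$ holomorphic. In the coordinate $\xi^s$ of the underlying surface, $\psi\,d\xi^2$ then has at most a simple pole.

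We have obtained a non-zero meromorphic quadratic differential on the Riemann sphere with at most three poles, all simple. This is a contradiction, because the divisor of such a differential has degree $-4$.
\end{proof}

\section{The index inequality}

In this section, we turn Proposition \ref{prop_bound} into an inequality for the index, and then prove Theorems \ref{thm_main} and \ref{thm_euler}.

\subsection{Finite dimensional approximation}

The following argument is that of \cite{BF04}. We include it to make clear that only a bound on the zero set is needed.

\begin{lemma}\label{lem_BU}
Let $H=H_0\oplus H_1$ and $H'=H_0'\oplus H_1'$ be Hilbert spaces. Suppose that $H_0,H_0'$ are real and infinite dimensional with the trivial $S^1$--action, and that $H_1,H_1'$ are complex with the scalar action. Let $l=l_0\oplus l_1\colon H\to H'$, where $l_0$ is an isomorphism and $l_1$ is complex linear and Fredholm. Let $\theta\colon H\to H'$ be a continuous equivariant map which vanishes on $H_0$ and sends bounded sets to relatively compact sets. If the zero set of $l+\theta$ is bounded, then $\ind_\C l_1\le0$.
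\end{lemma}
\begin{proof}
Take a sphere $\mathbb S\subset H$, centered at $0$, on which $l+\theta$ has no zero. As $l$ is Fredholm and $\theta$ is compact, $l+\theta$ is proper on $\mathbb S$. So its norm on $\mathbb S$ has a lower bound $\delta>0$.

Choose a finite dimensional invariant subspace $E'\subset H'$ with $E'+l(H)=H'$ and $\dim(E'\cap H_0')\ge2$, such that the orthogonal projection $\Pi$ to $E'$ satisfies $\|\theta-\Pi\theta\|<\delta$ on $\mathbb S$. Then $l+\Pi\theta$ maps $\mathbb S\cap l^{-1}(E')$ to $E'\setminus\{0\}$. Normalizing, we get an equivariant map of unit spheres
\[
S(\R^j\oplus\C^{s+d})\longrightarrow S(\R^j\oplus\C^s),\qquad d=\ind_\C l_1,
\]
which is a homeomorphism between the fixed spheres.

If $d>0$, compose it with the inclusion of the target into the source. The result is an equivariant self-map of degree $0$ whose restriction to the fixed sphere has degree $\pm1$. But the degree of an $S^1$--equivariant self-map of a representation sphere equals its degree on the fixed sphere \cite[Chapter II]{tD87}. Hence $d\le0$.
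\end{proof}

\begin{theorem}\label{thm_index}
If $X$ is an admissible orbifold, then $\ind(X,L)\le0$ for every Hermitian line bundle $L$ on $X$.
\end{theorem}
\begin{proof}
Fix $t$ as in Proposition \ref{prop_bound}; constants may now depend on $t$. Let $A_0$ be a connection with harmonic curvature. Since $b^-(X)=0$, the form $\omega_{A_0}$ is self-dual. For a real $1$--form $\alpha$, the connection $A=A_0-i\alpha$ has $\omega_A=\omega_{A_0}+d\alpha$.

Let $H_0$ and $H_1$ be the Sobolev $L^2_3$ completions of $\ker d^*\subset\Omega^1(X;\R)$ and $\Omega^1(L)$. Let $H_0'$ and $H_1'$ be the $L^2_2$ completions of $\Omega^-(X;\R)$ and $\Omega^+(L)\oplus\Omega^0(L)$. The left sides of \eqref{eq_main} define a map $l+\theta\colon H\to H'$, where
\begin{align*}
l(\alpha,a)&=\bigl(d^-\alpha,\ d_{A_0}^+a,\ \delta_{A_0}a\bigr),\\
\theta(\alpha,a)&=\bigl(\mu(a)^-,\ -i(\alpha\wedge a)^+,\ i\,a(\alpha^\sharp)\bigr).
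\end{align*}
The operator $l_0=d^-$ is an isomorphism because $b_1(X)=b^-(X)=0$. The operator $l_1$ differs from $d_{A_0}^+\oplus d_{A_0}^*$ by a term of order zero, so its index is $\ind(X,L)$. The map $\theta$ is equivariant and vanishes on $H_0$. It is continuous and compact, since $L^2_3$ is an algebra in dimension four and embeds compactly in $L^2_2$.

By Lemma \ref{lem_BU}, it remains to bound the zeros of $l+\theta$. They are smooth by elliptic regularity. The unweighted version of \eqref{eq_bochner}, combined with \eqref{eq_stokes}, identifies the operator of order zero in the Weitzenb\"ock formula:
\[
\bigl\langle(2d_A^*d_A^++d_Ad_A^*-\nabla_A^*\nabla_A)a,a\bigr\rangle=\Ric(a,\bar a)-2\langle\omega_A^-,\mu(a)\rangle.
\]
For a solution, $-2\langle\omega_A^-,\mu(a)\rangle=2|\mu(a)^-|^2\ge0$, $d_A^+a=0$ and $d_A^*a=-t\,a(\nabla f)$. Hence
\begin{align*}
\tfrac12d^*d|a|^2&=\re\langle\nabla_A^*\nabla_Aa,a\rangle-|\nabla_Aa|^2\\
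&\le C|a|\bigl(|a|+|\nabla_Aa|\bigr)-|\nabla_Aa|^2\le C'|a|^2.
\end{align*}
The mean value inequality gives $\sup|a|\le C\|a\|$, and the right side is bounded by Proposition \ref{prop_bound}.

Now $d^-\alpha=-\mu(a)^-$, $d^*\alpha=0$ and $b_1(X)=0$, so $\alpha$ is bounded in $L^5_1\subset C^0$. The elliptic estimate for $l_1$ then bounds $a$ in $L^5_1$. Since $L^5_j$ is an algebra for $j\ge1$, repeating these estimates bounds $(\alpha,a)$ in $L^5_3\subset L^2_3$.
\end{proof}

\begin{remark}\label{rem_maxima}
The condition on the indices in Definition \ref{def_adm} cannot be dropped. Adding a split unknotted $2$--sphere to $F$ preserves $b_1(X_F)=b^-(X_F)=0$. But it adds a summand $S^1\times S^3$ to $\Sigma_F$, which raises $\ind(X_F,L_k)$ by one, and this can be repeated. So an extension of our argument to non-ribbon surfaces has to use the connectedness of $F$.
\end{remark}

\subsection{Proof of Theorem \ref{thm_main}}

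We first treat ribbon surfaces.

\begin{proposition}\label{prop_ribbon}
Every ribbon surface $F$ bounded by $K$ satisfies
\[
2b_1(F)-e(F)\ge2P-e_0-4\varepsilon.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem_adm} and Theorem \ref{thm_index}, $\ind(X_F,L_k)\le0$ for $0<k<pq$. Since $N(k-1)\le N(k)$, Proposition \ref{prop_index} gives
\begin{equation}\label{eq_all_k}
2b_1(F)-e(F)\ge4g-4\bigl(N(k)+N(pq-1-k)\bigr).
\end{equation}
It remains to choose $k$ as in Proposition \ref{prop_lattice}.
\end{proof}

\begin{example}
For $T_{4,9}$, we have $P=2$ and $e_0=-36$, so $2b_1(F)-e(F)\ge36$. Lobb's M\"obius band has $e=-34$ \cite{Sab23}, and it attains equality. For $T_{3,7}$, we have $g=6$ and $N(12)+N(8)=1$, so \eqref{eq_all_k} gives $2b_1(F)-e(F)\ge20$. The Gordon--Litherland inequality gives only $32$ and $16$ in these two cases.
\end{example}

Local maxima can be traded for tubes.

\begin{lemma}\label{lem_tube}
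For every surface $F$ bounded by $K$, there is a ribbon surface $F'$ bounded by $K$ with $b_1(F')=b_1(F)+2m(F)$ and $e(F')=e(F)$.
\end{lemma}
\begin{proof}
By general position, each local maximum is the initial point of an arc along which the radius strictly increases, which ends near $\partial B^4$, and which is otherwise disjoint from $F$. We can take these arcs to be disjoint. View $F$ as a movie of links, parametrized by the radius. At a local maximum, a small split unknotted circle dies. Instead of capping it off, carry this circle along the arc, and merge it with $K$ by a trivial band near $\partial B^4$.

This removes the local maximum and creates one saddle. Topologically, it attaches a tube to $F$. So it increases $b_1$ by two and preserves the normal Euler number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_euler}]
By Proposition \ref{prop_OSS} and Lemma \ref{lem_JV}, $e(F)+2b_1(F)\ge2P+e_0$. This is the left inequality of \eqref{eq_euler}. The right inequality is Proposition \ref{prop_ribbon} for the surface $F'$ of Lemma \ref{lem_tube}.

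Suppose that $p$ is odd. For a ribbon surface, \eqref{eq_euler} reads $|e(F)-e_0|\le2(b_1(F)-P)$. In particular, the surface traced by the pinch moves has $(e,b_1)=(e_0,P)$. Since $\sigma(K)$ is even, \eqref{eq_bplus} shows that $e(F)\equiv2b_1(F)\pmod4$ for every $F$. So the two conditions in the theorem are necessary.

Conversely, the unknot bounds ribbon M\"obius bands with $e=2$ and with $e=-2$. Taking boundary connected sums of the pinch surface with $b-P$ such bands realizes every pair $(e,b)$ which satisfies the conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Comparing the two ends of \eqref{eq_euler}, we obtain
\[
b_1(F)+m(F)\ge P-\varepsilon.
\]
The pinch moves give a non-orientable ribbon surface with $b_1=P$. Hence $P-\varepsilon\le\gamma_r(T_{p,q})\le P$.
\end{proof}

\begin{thebibliography}{BKST25}

\bibitem[All23]{All23}
Samantha Allen,
{\it Nonorientable surfaces bounded by knots: a geography problem},
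New York J. Math. {\bf 29} (2023), 1038--1059.

\bibitem[Bai56]{Bai56}
Walter L. Baily, Jr.,
{\it The decomposition theorem for $V$--manifolds},
Amer. J. Math. {\bf 78} (1956), 862--888.

\bibitem[Bat14]{Bat14}
Joshua Batson,
{\it Nonorientable slice genus can be arbitrarily large},
Math. Res. Lett. {\bf 21} (2014), no. 3, 423--436.

\bibitem[BF04]{BF04}
Stefan Bauer and Mikio Furuta,
{\it A stable cohomotopy refinement of Seiberg--Witten invariants: I},
Invent. Math. {\bf 155} (2004), no. 1, 1--19.

\bibitem[BKST25]{BKST25}
Fraser Binns, Sungkyung Kang, Jonathan Simone and Paula Tru\"ol,
{\it On the nonorientable four-ball genus of torus knots},
Algebr. Geom. Topol. {\bf 25} (2025), no. 4, 2209--2251.

\bibitem[BL16]{BL16}
Maciej Borodzik and Charles Livingston,
{\it Semigroups, $d$--invariants and deformations of cuspidal singular points of plane curves},
J. Lond. Math. Soc. (2) {\bf 93} (2016), no. 2, 439--463.

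\bibitem[Coo26]{Coo26}
Benjamin Cooper,
{\it Non-orientable surfaces bounded by links of plane curve singularities},
arXiv:2612.51033.

\bibitem[tD87]{tD87}
Tammo tom Dieck,
{\it Transformation groups},
de Gruyter Stud. Math. {\bf 8}, Walter de Gruyter, Berlin, 1987.

\bibitem[Dol82]{Dol82}
Igor Dolgachev,
{\it Weighted projective varieties},
Group actions and vector fields, Lecture Notes in Math. {\bf 956}, Springer, Berlin, 1982, 34--71.

\bibitem[FS85]{FS85}
Ronald Fintushel and Ronald J. Stern,
{\it Pseudofree orbifolds},
Ann. of Math. (2) {\bf 122} (1985), no. 2, 335--364.

\bibitem[GL11]{GL11}
Patrick M. Gilmer and Charles Livingston,
{\it The nonorientable 4-genus of knots},
J. Lond. Math. Soc. (2) {\bf 84} (2011), no. 3, 559--577.

\bibitem[GM23]{GM23}
Sherry Gong and Marco Marengon,
{\it Nonorientable link cobordisms and torsion order in Floer homologies},
Algebr. Geom. Topol. {\bf 23} (2023), no. 6, 2627--2672.

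\bibitem[GL78]{GL78}
Cameron McA. Gordon and Richard A. Litherland,
{\it On the signature of a link},
Invent. Math. {\bf 47} (1978), no. 1, 53--69.

\bibitem[Him25]{Him25}
Keisuke Himeno,
{\it The unoriented band unknotting numbers of torus knots},
arXiv:2502.14304.

\bibitem[JV21]{JV21}
Stanislav Jabuka and Cornelia A. Van Cott,
{\it On a nonorientable analogue of the Milnor conjecture},
Algebr. Geom. Topol. {\bf 21} (2021), no. 5, 2571--2625.

\bibitem[Jo26]{Jo26}
Woohyeok Jo,
{\it Real Fr{\o}yshov invariants and lattice homology},
arXiv:2611.24670.

\bibitem[KW07]{KW07}
Anton Kapustin and Edward Witten,
{\it Electric-magnetic duality and the geometric Langlands program},
Commun. Number Theory Phys. {\bf 1} (2007), no. 1, 1--236.

\bibitem[Kaw81]{Kaw81}
Tetsuro Kawasaki,
{\it The index of elliptic operators over $V$--manifolds},
Nagoya Math. J. {\bf 84} (1981), 135--157.

\bibitem[Lob19]{Lob19}
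Andrew Lobb,
{\it A counterexample to Batson's conjecture},
Math. Res. Lett. {\bf 26} (2019), no. 6, 1789.

\bibitem[Lon20]{Lon20}
Vincent Longo,
{\it An infinite family of counterexamples to Batson's conjecture},
arXiv:2011.00122.

\bibitem[OSS17]{OSS17}
Peter Ozsv\'ath, Andr\'as Stipsicz and Zolt\'an Szab\'o,
{\it Unoriented knot Floer homology and the unoriented four-ball genus},
Int. Math. Res. Not. IMRN 2017, no. 17, 5137--5181.

\bibitem[Sab23]{Sab23}
Joshua M. Sabloff,
{\it On a refinement of the non-orientable $4$--genus of torus knots},
Proc. Amer. Math. Soc. Ser. B {\bf 10} (2023), 242--251.

\bibitem[Sin25]{Sin25}
Shreya Sinha,
{\it The non-orientable four-ball genus of a new infinite family of torus knots},
arXiv:2507.12606.

\bibitem[Tau16]{Tau16}
Clifford H. Taubes,
{\it On the behavior of sequences of solutions to $U(1)$ Seiberg--Witten systems in dimension $4$},
arXiv:1610.07163.

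\bibitem[Wit82]{Wit82}
Edward Witten,
{\it Supersymmetry and Morse theory},
J. Differential Geom. {\bf 17} (1982), no. 4, 661--692.

\end{thebibliography}
\end{document}
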